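\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\hE}{\widehat{\mathbb E}}\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\e}{\varepsilon}\newcommand{\rd}{{\rm d}}
\newcommand{\cD}{\mathcal D}\newcommand{\cT}{\mathcal T}\newcommand{\cR}{\mathcal R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Universality of the sine kernel for Wigner matrices\\ up to the mobility edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

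\begin{document}
\maketitle

\begin{abstract}
We study Hermitian Wigner matrices whose entries have finite variance and tail
exponent $\alpha\in(2,\infty]$, and we ask at which energies the local eigenvalue
statistics are given by the sine kernel. No Gaussian component is assumed. For
$\alpha\ge10/3$ we prove the sine kernel whenever $N^{2/3}(2-|E|)\to\infty$. For
$\alpha<10/3$ it persists \emph{outside} the support of the semicircle law, up to
distance $N^{6-2\alpha}$ if $\alpha\ge3$ and up to distance
$N^{(3-\alpha)/(2\alpha+2)}$ if $\alpha<3$. These two bounds are sharp, and beyond
them the statistics are Poisson.
\end{abstract}

\section{Introduction}

The eigenvalues of an $N\times N$ Hermitian Wigner matrix follow the semicircle law
on $[-2,2]$, and their local statistics are described by Dyson's sine kernel.
Johansson \cite{J} proved the second statement for entries with a Gaussian component
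of order one. Erd\H os, Ram\'{\i}rez, Schlein and Yau \cite{ERSY} reduced the variance
of this component to $N^{-3/4+\beta}$. Their theorem concerns sub-Gaussian entries and
the two point function, averaged over energies in a compact subinterval of $(-2,2)$.

The Gaussian component was removed in \cite{EPRSY,TV}, and universality at a fixed
energy is now known in great generality, see \cite{LSY}. The moment assumptions have
been lowered to $2+\epsilon$ moments by Aggarwal \cite{A}; see also \cite{Hi}, and
\cite{J2} for Gaussian divisible entries of finite variance. Bourgade and Huang
\cite{BH} recently showed that the sine process is characterized by its loop
equations. These results on the sine kernel keep the energy inside $(-2,2)$, at a fixed
distance from the edges.

Less is known at other energies. For light tails, the four moment theorem holds up to
the edge \cite{TV2}, and the largest eigenvalue has the Tracy--Widom law if and only if
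the tail is $o(x^{-4})$ \cite{LY}. For a tail $x^{-\alpha}$ with $\alpha<4$, the extreme
eigenvalues are created by the largest entries and form a Poisson process
\cite{So,ABP}. If $2<\alpha<4$, about $N^{2-\alpha/2}$ eigenvalues lie between the
edge of the semicircle and these extreme ones. To our knowledge their local statistics
have not been determined. (For L\'evy matrices, $\alpha<2$, the limiting spectrum is
the whole line; see \cite{ALY,ABL}.)

In this paper we remove the restriction on the energy and find where the sine kernel
ends. The answer can be guessed as follows. An entry of modulus $\theta>1$ creates an
outlier near $\theta+1/\theta$. At distance $t\le1$ from the edge, these outliers have
spacing $t^{1/2}N^{\alpha/2-2}$, and the other entries couple two of them with
strength $t^{1/4}N^{-1/2}$. The squared ratio of coupling to spacing is
$g=N^{3-\alpha}t^{-1/2}$. In analogy with the Rosenzweig--Porter model
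\cite{SW,LSY}, one expects the sine kernel for $g\gg1$ and Poisson statistics for
$g\ll1$. We prove this with no loss of logarithms or powers $N^\epsilon$. In
particular, for $2<\alpha<3$ the sine kernel holds at every fixed real energy.

The key observation is that the large entries can take over the role of the Gaussian
component. When $g\to\infty$, many entries are in resonance with the energy $E$, so
one more can be inserted without changing the local statistics. Repeated insertions
act like a Gaussian convolution. A single insertion is a step of the bead process, in
the form studied by Najnudel and Vir\'ag \cite{NV}. We also use Wegner's averaging
argument, recursive moment estimates as in \cite{LS}, and a saddle point analysis in
the spirit of \cite{J,Sh}. Nonanalytic corrections to the semicircle law, of the kind
appearing in \eqref{rho} below, occur on the global scale in \cite{BM}.

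\section{Main theorem and conditions}

Let $H=(h_{ij})$ be Hermitian, with $h_{ij}=N^{-1/2}\xi_{ij}$ independent for
$i\le j$. The $\xi_{ii}$ are real, centered and identically distributed, and each of
their moments is bounded uniformly in $N$. For $i<j$ the $\xi_{ij}$ are copies of a
variable $\xi$ with
\[
\EE\,\xi=\EE\,\xi^2=0,\qquad \EE|\xi|^2=1 .
\]
We assume one of the following conditions.
\begin{itemize}
\item $\alpha=\infty$: the law of $\xi$ may depend on $N$, and each of its moments is
bounded uniformly in $N$.
\item $2<\alpha<\infty$: the law of $\xi$ is fixed. For some $x_0$, the modulus and
the phase of $\xi$ are independent given $|\xi|\ge x_0$, and on $[x_0,\infty)$ the law
of $|\xi|$ has a density $f$ with
\[
\lim_{x\to\infty}x^{\alpha+1}f(x)=\mathfrak c>0,\qquad |f'(x)|\le Cx^{-\alpha-2}.
\]
\end{itemize}
Let $m_{sc}$ be the Stieltjes transform of the semicircle law, and define
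\begin{equation}\label{rho}
\varrho=\varrho_N(E)=\frac1{2\pi}\Big|\im\sqrt{E^2-4-4c_\alpha N^{1-\alpha/2}
\big(-im_{sc}(E+i0)\big)^\alpha}\,\Big| ,
\end{equation}
where $c_\alpha=\pi\mathfrak c/(2|\sin(\pi\alpha/2)|)$ if $\alpha<4$, and the last
term is omitted if $\alpha\ge4$. For fixed $|E|<2$ this is asymptotic to the
semicircle density. For $\alpha<10/3$ set
\[
e_N=N^{6-2\alpha}\quad(3\le\alpha<10/3),\qquad
e_N=N^{(3-\alpha)/(2\alpha+2)}\quad(2<\alpha<3).
\]
Let $\lambda_j$ be the eigenvalues of $H$, and let $p^{(k)}$ be the $k$-th marginal of
their symmetrized law, understood as a measure. Our main result is the following.

\begin{theorem}\label{main}
Let $E=E_N$ be a sequence of real energies, and let
$\mathcal X_N=\sum_j\delta_{N\varrho(\lambda_j-E)}$.

\smallskip\noindent
(i) Suppose that
\begin{equation}\label{cond}
N^{2/3}(2-|E|)\to\infty\quad\text{if }\alpha\ge\tfrac{10}3,\qquad\qquad
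(|E|-2)_+/e_N\to0\quad\text{if }\alpha<\tfrac{10}3 .
\end{equation}
Then $\mathcal X_N$ converges in law to the sine process, and for every $k$ and
$O\in C_c(\RR^k)$,
\begin{equation}\label{sine}
\int O(a)\,\frac1{\varrho^{k}}\,p^{(k)}\Big(E+\frac{a_1}{N\varrho},\dots,
E+\frac{a_k}{N\varrho}\Big)\rd a\;\longrightarrow\;
\int O(a)\det\Big(\frac{\sin\pi(a_i-a_j)}{\pi(a_i-a_j)}\Big)_{i,j=1}^k\rd a .
\end{equation}

\noindent
(ii) Let $\alpha<4$, fix $\beta>0$, and suppose that $|E|\le N^{2/\alpha-1/2-\beta}$.
If $\alpha<10/3$, then \eqref{cond} is also necessary for the convergence of
$\mathcal X_N$ to the sine process. If either $\alpha<10/3$ and
$(|E|-2)/e_N\to\infty$, or $\alpha\ge10/3$ and $|E|-2\ge N^{\alpha-4+\beta}$, then
$\mathcal X_N$ and its correlation functions converge to those of the Poisson process
of intensity one.
\end{theorem}

The case $\alpha=\infty$, $k=2$ contains the theorem of \cite{ERSY}. The main new
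content is the case $\alpha<4$, where $N^{2/\alpha-1/2}$ is the scale of the largest
eigenvalue. Two windows are left open. For $\alpha<10/3$ and $|E|-2\asymp e_N$ we show
that the limit is not the sine process, but we do not identify it. For
$\alpha\ge10/3$ we make no statement in the neighborhood of the edge that lies between
the ranges in (i) and (ii).

\medskip
{\it Conventions.} The letters $C,c$ denote positive constants, and $\lesssim$,
$\asymp$ hold up to such constants. An event holds with very high probability
(w.v.h.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write
$o_K(1)$ for a quantity that vanishes as first $N\to\infty$ and then $K\to\infty$.

\subsection{Outline of the proof}

{\it Step 1.} In Section \ref{sec:loop} we integrate out one matrix entry exactly and
obtain a loop equation for the Stieltjes transform. It has the usual term, which comes
from the small entries, and a jump term, which comes from the resonant ones. It gives
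a local law down to the eigenvalue spacing.

\medskip\noindent
{\it Step 2.} Inside the spectrum the jump term is negligible, and \cite{BH} applies.
Beyond the mobility edge only the jump term survives, and the equation becomes the
moment recursion of a Poisson process. Both cases are treated in Section
\ref{sec:proof}.

\medskip\noindent
{\it Step 3.} Between these ranges we show, in Section \ref{sec:insert}, that the
local statistics are invariant under insertion of a resonant entry, and hence under a
Gaussian convolution. The contour integral formula for the latter then gives the sine
kernel (Appendix \ref{sec:gauss}).

\section{The self-consistent density}\label{sec:dens}

We conjugate $H$ by an independent uniform permutation, so that the indices are
exchangeable. Independence of the entries is then understood conditionally on this
permutation. Replacing $H$ by $-H$, we assume $E\ge0$. If $E>3$, we divide $H$ and $E$
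by $E/3$. From now on $0\le E\le3$, and the off-diagonal entries have variance $v/N$,
where $v\le1$ and $v<1$ only if $E=3$.

If $\alpha\ge4$, we use $7/2$ in place of $\alpha$ in the next definition and in all
upper bounds. Set
\[
\e=N^{1-\alpha/2}v^{\alpha/2},\qquad \kappa=\e+(2-E)_+ .
\]
The variable $\theta=|h_{12}|$ satisfies $N\PP(\theta>t)\lesssim\e t^{-\alpha}$. For
finite $\alpha$ it has a density $f_N$ on $\theta\ge x_0(v/N)^{1/2}$, and
\begin{equation}\label{fN}
N\big(f_N(\theta)+\theta|f_N'(\theta)|\big)\lesssim\e\,\theta^{-\alpha-1}.
\end{equation}

Let $G(z)=(H-z)^{-1}$ and $m(z)=N^{-1}\Tr G(z)$. Let $m_0(z)$ be the Stieltjes
transform of the semicircle law of variance $v$, and put $m_0=m_0(E+i0)$ and
$\theta_0=1/|m_0|\ge1$. For $\alpha<4$ define, as a boundary value,
\[
\Psi=N\,\EE\,\frac{\theta^4m_0^4}{1-\theta^2m_0^2}=(c_\alpha+o(1))\,\e\,(-im_0)^\alpha,
\qquad \e_*=\frac\pi2N\theta_0f_N(\theta_0)\asymp\e .
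\]
The asymptotics follow from \eqref{fN} and
$\int_0^\infty x^{3-\alpha}(1+x^2)^{-1}\rd x=\pi/(2|\sin(\pi\alpha/2)|)$. If
$E\ge2-o(1)$, then $\im\Psi=-(1+o(1))\e_*$. For $\alpha\ge4$ put $\Psi=\e_*=0$. For
$\im z>0$ set
\[
P(z)=1+\Psi+zm+vm^2=v(m-m_*)(m-m_-),\qquad m_*=\frac{-z+R}{2v},\quad m_-=\frac{-z-R}{2v},
\]
where $R^2=z^2-4v(1+\Psi)$ and $\im R>0$. We extend $P$ and $m_*$ to $\im z<0$ by
conjugation. The explicit formulas give, for $z=E+i\eta$ and $0\le\eta\le1$,
\begin{equation}\label{rJ}
r(\eta):=|R|\asymp(|E-2|+\e+\eta)^{1/2},\qquad
J(\eta):=\im m_*\asymp\frac{\kappa+\eta}{r(\eta)} .
\end{equation}
One of the two roots is within $2|P|/|R|$ of $m$. Since $\im m>0$ and
$\im m_-\le-\im m_*$, we conclude that
\begin{equation}\label{stab}
\im m\le\im m_*+\frac{2|P|}{|R|},\qquad\text{and}\qquad
|m-m_*|\le\frac{2|P|}{|R|}\quad\text{if }\ \frac{2|P|}{|R|}\le\im m_* .
\end{equation}

Put
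\[
r_0=r(0),\qquad J_0=J(0),\qquad \Delta=\frac1{NJ_0},\qquad
x_j=\frac{\lambda_j-E}\Delta,\qquad g=\frac{vN\kappa^2}{r_0}.
\]
Up to the rescaling of $H$, we have $J_0=(1+o(1))\pi\varrho$. So we have to study the
points $x_j$, whose intensity is $1/\pi$. After passing to a subsequence, every case
of Theorem \ref{main} falls into one of three regimes:
\begin{itemize}
\item[(I)] $2-E\gg\max(\e,N^{-2/3})$;
\item[(II)] $\alpha<10/3$, $\ 2-E\le C\e$ and $g\to\infty$;
\item[(III)] $\alpha<4$, $\ E>2$, $\ g=O(1)$, $\ r_0^2\ge N^c\e$ and $N\e r_0\ge N^c$.
\end{itemize}
Indeed, for $2-E\le C\e$ we have $g\asymp N^{3-\alpha}v^{\alpha+1}/r_0$. Thus
\eqref{cond} leads to (I) or (II), and part (ii) leads to (III), with $g\to0$ in the
Poisson case. In all three regimes there is a $c_1>0$ such that
\begin{equation}\label{scales}
\e,\Delta\le N^{-2c_1},\qquad N\e\ge N^{c_1},\qquad r_0\gtrsim N^{-1/3},\qquad
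r_0^2/\Delta\asymp N\kappa r_0\to\infty .
\end{equation}

We will use three standard estimates. Here $\|M\|_p$ is the Schatten norm.

\begin{lemma}\label{quad}
Let $A$ have one or two columns of length at most $N$, with independent entries
distributed as $h_{12}$ or $\bar h_{12}$. Let $M$ be deterministic and let
$1<p<\alpha/2$. Then
\begin{itemize}
\item[(a)] $\EE\|A^*MA-\frac vN\Tr M\|\lesssim\frac vN\|M\|_p$;
\item[(b)] $\|a^*Ma'\|_{L^{2p}}\lesssim\frac vN\|M\|_2$ for two different columns $a,a'$;
\item[(c)] if $M\ge0$, then $A^*MA\ge c\frac vN\Tr M$ with probability at least
$1-Ce^{-c\Tr M/\|M\|}$.
\end{itemize}
\end{lemma}

\pf For (a), apply the von Bahr--Esseen inequality to the diagonal terms and compute
the variance of the others. For (b), apply the Marcinkiewicz--Zygmund inequality
twice. For (c) with one column $a$, condition on the set $S$ of indices with
$|a_j|\le C_0(v/N)^{1/2}$, where $C_0$ is large, and on the other entries. By
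Cherno{f}f's bound, $\sum_{j\in S}M_{jj}\ge\frac12\Tr M$ outside an event of the stated
probability. Then apply Talagrand's inequality to the convex function
$\|M^{1/2}a\|$. For two columns, apply this bound to the distance of each vector
$M^{1/2}a$ from the line spanned by the other. \qed

\section{The loop equation and the local law}\label{sec:loop}

Fix $D\ge1$ and a small $\delta>0$. For $\Delta\le\eta\le1$ let
\[
\cD=\{z:|z-E|\le D\eta,\ |\im z|\ge\eta/D\},
\]
and let $\cD'$ be the same set with $2D$ in place of $D$. We write $X\prec Y$ if
$X\le N^{C\delta}Y$ w.v.h.p. The constants in exponents do not depend on $\delta$. In
the next two lemmas we assume that
\begin{equation}\label{hyp}
|m(E+i\eta')-m_*(E+i\eta')|\le J(\eta')/2\quad\text{w.v.h.p., uniformly in }
N^\delta\eta\le\eta'\le1 .
\end{equation}
We call $\eta$ {\it resonant} if $\alpha<4$ and $\kappa+\eta\le N^{-c_1}$.

A {\it weight} is a function $W$ of the spectrum that lies between two powers of $N$
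and changes by a bounded factor under perturbations of rank at most four. We write
$\hE X=\EE[WX]/\EE W$. The measure $\hP$ is exchangeable, and the conditional laws of
the first two rows have bounded densities with respect to those under $\PP$.

Write $H=H^0+V$, where $V=\theta\sigma$ consists of the entries $h=h_{12}$ and
$\bar h$. As a $2\times2$ matrix, $\sigma$ depends only on the phase of $h$ and has
eigenvalues $\pm1$. A superscript $0$ refers to $H^0$. Let $B(z)$ be the upper left
$2\times2$ block of $G^0(z)$. By Schur's formula,
\begin{equation}\label{Xi}
\Xi(z):=-B(z)^{-1}=z-{\rm diag}(h_{11},h_{22})+A^*G^{(12)}(z)A ,
\end{equation}
where $G^{(12)}$ is the resolvent of the minor $H^{(12)}$, and $A$ consists of the
first two columns of $H$ without their first two entries. Set
\[
b^2=\sup_{\cD'}\big(|B_{11}B_{22}|+|B_{12}|^2+|B_{21}|^2\big),\qquad
d=\sup_{\cD'}\big(|B_{12}|+|B_{21}|\big),\qquad b_*=N^{-\delta}(N/v)^{1/2}.
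\]
For resonant $\eta$, let $\cT$ be the event that $\|\Xi-\theta_0\|\le N^{-c_2}$ on
$\cD'$, with a small constant $c_2$. Otherwise let $\cT=\emptyset$.

\begin{lemma}\label{apriori}
On $\cD'$ we have $N^{-1}\sum_x|G_{xx}|^2\prec1/v$ and
$\max_{x,y}|G_{xy}|\prec(N/v)^{1/2}$. For some $q>\alpha$,
\begin{equation}\label{bmom}
\hE\min(b,b_*)^4\prec v^{-2},\qquad \hE\min(b,b_*)^q\prec1,\qquad
v\,\hE\big[d^2{\bf 1}(b\le b_*)\big]\prec\frac{J(\eta)}{N\eta}.
\end{equation}
The same bounds hold, without truncation, with $G$ in place of $B$. If $\eta$ is
resonant, then $\hP(\cT^c)\le N^{-c}$.
\end{lemma}

\pf Let $\Gamma=\Gamma(\eta')=\im G(E+i\eta')$, and let $\langle\cdot\rangle$ denote
the average over $x$. For $\eta'\ge N^\delta\eta$ we have
$\Tr\Gamma/\|\Gamma\|\gtrsim N^\delta$ by \eqref{hyp}. Removing a row and column changes
$\Tr G$ by $O(1/\eta')$. So Schur's formula and Lemma \ref{quad}(c) give
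$\im(-1/G_{xx})\gtrsim v\im m$ w.v.h.p., that is,
$|G_{xx}|^2\lesssim\Gamma_{xx}/(v\im m)$. Since $\eta'\Gamma(\eta')$ is increasing, we
obtain for all $\eta\le\eta'\le1$
\begin{equation}\label{Gam}
\langle\Gamma_{xx}\rangle\prec J(\eta'),\qquad\langle\Gamma_{xx}^2\rangle\prec1/v .
\end{equation}
(If $N^\delta\eta>1$, these bounds are trivial.) By H\"older's inequality and
$\Gamma\le1/\eta'$,
\[
\langle\Gamma_{xx}^{q/2}\rangle\prec
\min\big\{J^{2-q/2}v^{1-q/2},\ J\,\eta'^{\,1-q/2}\big\}.
\]
We claim that this is bounded for $q$ slightly larger than $\alpha$. This is clear if
$v=1$. If $v<1$, then $J\asymp\e+\eta'$, and the second expression handles
$\eta'\ge\e$. For $\eta'<\e$ we use $\e^{2-\alpha/2}v^{1-\alpha/2}\le N^{-c}$, which
it suffices to check at the endpoints of the range $N^{1-4/\alpha}\le v\le1$.

On $\cD'$ we have $|G(z)|\lesssim\Omega:=1+\sum_{2^k\eta\le1}\Gamma(2^k\eta)$ as
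operators, so $|G_{xy}|^2\lesssim\Omega_{xx}\Omega_{yy}$. By exchangeability, this gives
all the bounds for $G$ except the one on $d$. That one follows from
$\sum_y|G_{xy}|^2=\im G_{xx}/\im z$ and subharmonicity.

Let $\eta$ be resonant, and put $z_0=E+iN^{-c_0}$ with $c_0$ small. By \eqref{hyp} and
\eqref{rJ}, $m(z_0)=m_0+O(N^{-c})$. Schur's formula and Lemma \ref{quad}(a) then give
$G_{11}(z_0)=m_0+O(N^{-c})$ with $\hP$-probability $1-O(N^{-c})$. We integrate
$|\partial_zG_{11}|\le\im G_{11}/\im z$ from $z_0$ to $\cD'$ and use the first bound in
\eqref{Gam}. This shows that $G_{11}=-\theta_0^{-1}+O(N^{-c})$ on $\cD'$ with the same
probability. The same holds for $G_{22}$, and $\hE\sup|G_{12}|^2\prec J(\eta)^2\le N^{-c}$.

Finally we pass from $G$ to $B$. The event $\theta\le2(v/N)^{1/2}$ has conditional
$\hP$-probability at least $c$ given $H^0$, so we may work on it. With
$\ell=hB_{21}+\bar hB_{12}$ and $Z=\det(1+BV)=1+\ell-\theta^2\det B$, we have
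\begin{equation}\label{GB}
G_{11}=B_{11}/Z,\qquad G_{22}=B_{22}/Z,\qquad G_{12}=(B_{12}-h\det B)/Z ,
\end{equation}
and the inverse relations have the same form. Hence $\min(b,b_*)$ is comparable to
its analogue for $G$. For $b\le b_*$ the off-diagonal entries differ by
$O((v/N)^{1/2}b^2)$, up to bounded factors. The claims follow, since
$J(\eta)\gtrsim\eta$ and $Nv\ge N^c$. \qed

On $\cT$, the quadratic polynomial $Z$ in $\theta$ has a root
$\vartheta(z)=\theta_0+O(N^{-c_2})$ and a root $\vartheta_-(z)=-\theta_0+O(N^{-c_2})$.
Both are analytic in $z$. If $\Xi y=\vartheta\sigma y$ with $\|y\|=1$, then
$0<y^*\sigma y\le1$. Hence $\im\vartheta\ge\im z$ for $\im z>0$. By the Schwarz--Pick and
Harnack inequalities, for $z,z'\in\cD$,
\begin{equation}\label{pick}
|\vartheta'(z)|\lesssim\frac{|\im\vartheta(z)|}\eta,\qquad
\int_\RR\frac{|\vartheta'(z')|\,\rd\theta}{|\theta-\vartheta(z)||\theta-\vartheta(z')|}
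\lesssim\frac1\eta .
\end{equation}

\begin{lemma}[Loop equation]\label{loop}
Let $z,z_1,\dots,z_k\in\cD$, and let $F$ be a polynomial in $m(z_1),\dots,m(z_k)$.
Suppose that its derivatives of order $j\le2$ are $O((N\eta)^jW)$ within distance
$C/(N\eta)$ of these arguments, where $W$ is a weight. Then
\begin{equation}\label{loopeq}
\EE[P(z)F]=-\frac v{N^3}\sum_l\EE\big[\Tr G(z)G(z_l)^2\,\partial_lF\big]
+\frac{\e_*}\pi\,\EE\Big[{\bf 1}_\cT\int_\RR\frac{F_\theta-F^0}{\theta-\vartheta(z)}\,
\rd\theta\Big]+O(\mathfrak e\,\EE W).
\end{equation}
Here $F_\theta$ is $F$ evaluated at
$m^0(z_l)+\frac{\vartheta'(z_l)}{N(\theta-\vartheta(z_l))}$, and $\sigma$ has the law of
the phase in the tail. The error is $\mathfrak e=N^{-c}(\kappa+\eta)$, and
$\mathfrak e=N^{-c}\kappa$ if $\eta\asymp\Delta$.
\end{lemma}

\pf We may take $\im z>0$. All errors below are measured in units of $\EE W$. By
\eqref{rJ} and \eqref{scales},
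\[
\mathfrak e_0:=N^{-1}+(\e/N)^{1/2}+N^{-1}(J(\eta)/\eta)^{1/2}\le N^{-c}\kappa .
\]
If $\eta$ is not resonant, then $\e\le N^{-c}(\kappa+\eta)$, and $\e\le N^{-c}\kappa$
when $\eta\asymp\Delta$. So it suffices to obtain an error
$\prec\mathfrak e_0+\e N^{-c}$ in the resonant case and $\prec\mathfrak e_0+\e$
otherwise. Let
\[
L=\Tr VG(z)=\theta\,\partial_\theta\log Z(z),\qquad\text{and note that}\qquad
m-m^0=-N^{-1}\partial_z\log Z .
\]
The identity $N(1+zm)=\Tr HG$ gives
\[
\EE[(1+zm)F]=\EE[h_{11}G_{11}F]+\tfrac{N-1}2\,\EE[LF].
\]

{\it Negligible terms.} Compare $G_{11}F$ with its value at $h_{11}=0$. Outside an event
of $\hP$-probability $\prec1/N$, the difference is
$O(|h_{11}|\sup_{\cD'}|G_{11}|^2W)$. On that event we use $|h_{11}G_{11}|\prec1$. As
$\EE h_{11}=0$, the first term is $\prec1/N$. Next, $\hP(b>b_*)\prec N^{-2}$ by
\eqref{bmom}, while $|L|\prec\theta(N/v)^{1/2}$ and $b$ is independent of $h$. So the
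event $b>b_*$ contributes $\prec1/N$. From now on $b\le b_*$.

{\it Expansion in $h$.} Let
\[
Q=(\ell-\ell^2-2\theta^2\det B)(z)\,F^0-N^{-1}\ell(z)\sum_l\ell'(z_l)\,\partial_lF^0 .
\]
For $\theta b\le1/4$, Taylor's and Cauchy's formulas give
$|LF-Q|\lesssim(\theta^3db^2+\theta^4b^4)W$. Hence this range contributes
$\prec(\e b^\alpha+v^{3/2}N^{-1/2}db^2)W$ to $N\EE_h|LF-Q|$. By \eqref{bmom}, the second
term has expectation $\prec\mathfrak e_0$.

For $\theta b>1/4$ we have $\theta\ge N^\delta(v/N)^{1/2}/4$. So either \eqref{fN}
applies, or $\alpha=\infty$ and this range is negligible. Write
$Z=(1-\theta\mu_+)(1-\theta\mu_-)$, where $|\mu_\pm|\lesssim b$. Then
\[
|L|\lesssim\min\Big\{\sum_\pm\Big|\frac{\theta\mu_\pm}{1-\theta\mu_\pm}\Big|,\
\frac\theta\eta\Big\},\qquad |Q|\lesssim\theta^2b^2W .
\]
Thus this range contributes $\prec\e b^\alpha W$ as well. By \eqref{bmom} and H\"older's
inequality, the total contribution of $LF-Q$ on $\cT^c$ is admissible.

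{\it The resonance.} On $\cT$, put $\theta_1=N^{-c_3}$ with $c_3$ much smaller than
$c_2$. The range $\theta\le\theta_1$ contributes
$\prec\e(\theta_1^{4-\alpha}+N^{-c_2})+\mathfrak e_0$. For $\theta>\theta_1$ we have
\[
LF-Q=(L+2\theta^2m_0^2)F^0+L(F-F^0)+O\big((\theta+\theta^2)N^{-c_2}W\big),\qquad
L=\frac\theta{\theta-\vartheta}+\frac\theta{\theta-\vartheta_-}.
\]
The error term contributes $O(\e N^{-c})$. By \eqref{fN}, the Cauchy transform of $f_N$
is H\"older continuous near $\theta_0$ in the closed upper half-plane. So in the first
term we may replace $\vartheta,\vartheta_-$ by $-1/m_0,\,1/m_0$. This gives
\[
\tfrac N2\,\EE_h\big[(L+2\theta^2m_0^2){\bf 1}(\theta>\theta_1)\big]=-\Psi+O(\e N^{-c}).
\]
For the second term, Cauchy's estimate gives $|\vartheta'|,|\vartheta_-'|\lesssim
N^{-c_2}/\eta$. Therefore
\[
m-m^0=\frac{\vartheta'}{N(\theta-\vartheta)}+O\Big(\frac{N^{-c_2}}{N\eta}\Big).
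\]
Hence the range $|\theta-\theta_0|\ge N^{-c_2/2}$ contributes $\prec\e N^{-c}$, both
here and in the integral in \eqref{loopeq}. In the remaining range,
$\frac N2\theta f_N(\theta)=\frac{\e_*}\pi(1+O(N^{-c}))$. This yields the jump term of
\eqref{loopeq}. Moreover, $\Psi\,\EE[F^0{\bf 1}_\cT]$ may be replaced by $\Psi\,\EE F$.

{\it The main term.} Since $\EE h=\EE h^2=0$,
\[
\tfrac N2\,\EE_hQ=-vB_{11}B_{22}F^0-\frac v{2N}\sum_l
\big(B_{21}(z)B_{12}'(z_l)+B_{12}(z)B_{21}'(z_l)\big)\partial_lF^0 .
\]
We replace $B,F^0$ by $G,F$ and drop the restriction $b\le b_*$. If $b\le b_*$ and
$\theta b\le1/4$, the cost is $O(vb^2(\theta d+\theta^2b^2)W)$ by \eqref{GB}. Otherwise
we bound the two expressions separately. By \eqref{bmom} and the Schwarz inequality,
the total cost is
\[
\prec\big(\tfrac vN\hE[d^2{\bf 1}(b\le b_*)]\big)^{1/2}+(\e/N)^{1/2}+\hP(b>b_*)^{1/2}
\prec\mathfrak e_0 .
\]
Finally we average the pair $(1,2)$ over all pairs of distinct indices. Adding the
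terms with equal indices costs $\prec1/N$. We obtain $-v\EE[m^2F]$ and the first term
on the right side of \eqref{loopeq}. \qed

\begin{proposition}\label{local}
For every $\delta>0$, \eqref{hyp} holds with $\eta=\Delta$. For fixed $p$, the norm
$\|P(E+\Delta w)\|_{L^p}$ is $O(\kappa)$, locally uniformly in $w\in\CC\setminus\RR$.
Moreover, for $K\ge1$,
\begin{equation}\label{Pbound}
\limsup_{N\to\infty}\kappa^{-1}\|P(E+iK\Delta)\|_{L^p}\le C_pK^{-1/2}.
\end{equation}
\end{proposition}

\pf Assume \eqref{hyp}. Let $z=E+i\eta$, or let $z\in\cD$ and $\eta\asymp\Delta$. Put
\[
r=r(\eta),\qquad y=\frac r{N\eta}\lesssim r^2,\qquad \Pi=|P|+y,\qquad X=y+(\e y)^{1/2}.
\]
Since $(\partial_mP)^2=R^2+4vP$, we have $|\partial_mP|\lesssim r+\Pi^{1/2}$. Hence
$W=\Pi^{2p-1}$ is a weight, and Lemma \ref{loop} applies to $F=P^{p-1}\bar P^p$. We use
$\Tr|G|^3\lesssim N\eta^{-2}\im m$, \eqref{stab} and \eqref{pick}, and get
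\[
\EE|P|^{2p}\lesssim\EE\Big[\Big(\frac{r+\Pi/r}{(N\eta)^2}+\frac\e{N\eta}\Big)
(r+\Pi^{1/2})\,\Pi^{2p-2}\Big]+\mathfrak e\,\EE\,\Pi^{2p-1}.
\]
As $X\lesssim r^2$, the factor multiplying $\Pi^{2p-2}$ is at most
$C(X^2+X^{1/2}\Pi^{3/2})$. Young's inequality gives
\begin{equation}\label{Pgen}
\|P\|_{L^{2p}}\le C_p\big(y+(\e y)^{1/2}+\mathfrak e\big).
\end{equation}
If $\eta\ge N^{\delta/2}\Delta$, the right side is $O(N^{-\delta/4}rJ(\eta))$. Then
Markov's inequality and \eqref{stab} give $|m-m_*|\le J/2$ at $E+i\eta$ w.v.h.p.
Condition \eqref{hyp} is empty for $\eta>N^{-\delta}$, so finitely many iterations prove
it for $\eta=\Delta$. The other claims follow from \eqref{Pgen}, because
$y\asymp\kappa/K$ at $\eta=K\Delta$. \qed

\section{Insertion of resonant entries}\label{sec:insert}

In this section we work in regime (II). Define the Nevanlinna function
\begin{equation}\label{sdef}
s_N(w)=\frac{m(E+\Delta w)-\re m_*(E)}{J_0}=\sum_j\frac1{x_j-w}-a_N .
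\end{equation}
In regimes (I) and (II) we have $\Delta=o(\kappa)$, and so
$m_*(E+\Delta w)=m_*(E)+o(J_0)$ for $\im w>0$. By Proposition \ref{local} and
\eqref{stab}, all moments of $\im s_N(w)$ are bounded, and
\begin{equation}\label{sinf}
\limsup_{N\to\infty}\PP\big(|s_N(iK)-i|>t\big)\le\frac C{t^2K},\qquad0<t<1/2 .
\end{equation}
Hence $s_N$ is tight for locally uniform convergence. We pass to a subsequence along
which its law converges to some $\nu$. The tails are uniformly small:
\begin{equation}\label{tails}
\sum_{|x_j|>K}x_j^{-2}\le\frac{2\im s_N(iK)}K=o_K(1)\quad\text{in probability.}
\end{equation}
So $\nu$-almost every $s$ has a nonempty configuration of poles $x_j$ and no linear
term. Put $\omega=vJ_0$. We have
\begin{equation}\label{omega}
\omega\le N^{-c},\qquad \Delta/\omega\asymp r_0/g\to0,\qquad N\e\omega\asymp g\to\infty .
\end{equation}

\begin{lemma}\label{deloc}
Fix $K,t>0$. With probability $1-o(1)$, every unit eigenvector $u$ whose eigenvalue
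satisfies $|\lambda-E|\le K\Delta$ obeys $\max_x|u_x|^2<t$.
\end{lemma}

\pf Suppose that $|u_x|^2\ge t$. We first show that, outside a single event of
probability $o(1)$, there is an index $j$ with
\begin{equation}\label{vel}
\re(\bar u_xh_{xj}u_j)\ge c_t>0 .
\end{equation}
Remove the $x$-th coordinate from $u$ and from the $x$-th column of $H$, and call the
resulting vectors $u'$ and $a$. Write $a=a'+a''$, where $a''$ contains the entries of
modulus larger than $N^{-c}$, with $c$ small. With probability $1-o(1)$, $a''$ has at
most $C$ nonzero entries for every $x$. Let $z_0=E+i\eta_0$, where $\eta_0$ is a small
constant, and let $G_0=G^{(x)}(z_0)$. Talagrand's inequality, conditionally on $a''$,
and \eqref{Pgen} give w.v.h.p.
\[
a'^*G_0a'=vm_0(z_0)+o(1),\qquad |a'^*G_0a''|\le o(1)\|G_0a''\| .
\]
In particular $\|G_0a'\|^2=\|G_0^*a'\|^2\lesssim1/\eta_0$. The eigenvalue equation
reads
\[
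u'=-u_xG_0a+(\lambda-z_0)G_0u',\qquad a^*u'=(\lambda-h_{xx})u_x .
\]
The first relation shows that $\|G_0a\|$ is bounded, and hence so is $\|G_0a''\|$.
Substituting it into the second one, we get
\[
\bar u_x\,a''^*u'=(E+vm_0(z_0))|u_x|^2+O(\eta_0^{1/2})+o(1).
\]
The real part is at least $t/2$ if $\eta_0$ is small. This proves \eqref{vel}.

It remains to show that such an eigenvector with $(x,j)=(1,2)$ exists with probability
$o(N^{-2})$. Condition on $H^0$ and $\sigma$. By \eqref{vel}, $\theta\ge c_t$, and some
analytic eigenvalue branch in the window has $\theta\,\partial_\theta\lambda\ge2c_t$.
Since $Z$ is quadratic in $\theta$, almost every level is attained at most twice as
$\theta$ varies. By \eqref{fN}, the conditional probability is therefore
$O(\e\Delta/N)=O(N^{-2})$.

In addition, $\|G^{(12)}(E+i\Delta)A(u_1,u_2)^T\|\le K+1$ by the eigenvalue equation.
So the smallest eigenvalue of $A^*|G^{(12)}(E+i\Delta)|^2A$ must be bounded. This event
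does not depend on $\theta$, and its probability is $o(1)$. Indeed, for $k\ge1$ this
matrix is at least
\[
(k\Delta)^{-1}A^*\im G^{(12)}(E+ik\Delta)A\ \ge\ c\,\omega/(k\Delta)\to\infty,
\]
where the inequality holds with probability $1-o_k(1)$ by \eqref{sinf} and Lemma
\ref{quad}(c). \qed

Let $s$ be a Nevanlinna function with poles $x_j$, and let $\gamma_j$ be independent
standard complex Gaussians. For $\chi\in\RR$ define
\[
T_\chi s=s+\frac{\zeta'}{\chi-\zeta},\qquad
\zeta(w)=s(w)+\sum_j\frac{|\gamma_j|^2-1}{x_j-w}.
\]
The law of $T_\chi s$ is jointly continuous in $(\chi,s)$ at every nonconstant $s$
without a linear term, by the inequality in \eqref{tails}.

\begin{lemma}\label{inv}
The law $\nu$ is invariant under $T_\chi$ for every $\chi\in\RR$.
\end{lemma}

\pf Fix a bounded interval $I$ and put $z_K=E+iK\Delta$. For the pair $e=\{1,2\}$, let
$\cR_e$ be the event that
\begin{itemize}
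\item[(1)] $\|\Xi(z_K)-\theta_0\|\le N^{-c_2}$, $\ \|\im\Xi(z_K)\|\le2\omega$, and all
entries of rows $1,2$ other than $h,\bar h$ have modulus less than $1/2$;
\item[(2)] the largest eigenvalue of $V-\re\Xi(z_K)$ is $\omega\chi$ with $\chi\in I$.
\end{itemize}
Define $\cR_e$ in the same way for the other pairs, and let $Y=\sum_e{\bf 1}(\cR_e)$.
Condition (1) depends only on $H^0$. It has probability $1-o_K(1)$ by Lemma
\ref{apriori}, Lemma \ref{quad}(a) and \eqref{sinf}. Given (1) and $\sigma$, condition
(2) confines $\theta$ to an interval of length $(1+o(1))\omega|I|$ near $\theta_0$, and
$\chi$ is then asymptotically uniform in $I$. Thus
\[
\PP(\cR_e)=(1+o_K(1))f_N(\theta_0)\,\omega|I|,\qquad \EE Y\asymp g\to\infty .
\]

{\it Concentration of $Y$.} Two intersecting pairs cannot both be counted, by (1).
Consider $e=\{1,2\}$ and $e'=\{3,4\}$, with entries of moduli $\theta,\theta'$. The
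inverse of the upper left $4\times4$ block of $G(z_K)$ has the form
\[
\begin{pmatrix}V-\Theta&-U\\-\tilde U&V'-\Theta'\end{pmatrix},
\qquad\text{so that}\qquad \Xi(z_K)=\Theta+U(V'-\Theta')^{-1}\tilde U .
\]
Here $\Theta,\Theta',U,\tilde U$ are given by Schur's formula and do not depend on
$\theta,\theta'$. Let $\tau=\|U\|+\|\tilde U\|$. By Lemma \ref{quad}(b) and
\eqref{omega},
\[
\|\tau\|_{L^{2p}}\le\omega\,(CK^{-1/2}+o(1))\qquad\text{for some }p>1 .
\]
By Lemma \ref{quad}(c), $\im\Theta,\im\Theta'\ge c\omega$ with probability $1-o_K(1)$.
Using it at height $N^\delta\Delta$, together with the fact that $\im G(E+i\eta)/\eta$
decreases in $\eta$, we also get $\im\Theta,\im\Theta'\ge cN^{-\delta}\omega$ w.v.h.p.

We estimate the area of the set of $(\theta,\theta')$ on which $\cR_e\cap\cR_{e'}$
occurs. It is always $O(\omega)$. For small $c_4$, the event
$\tau^2\ge N^{-c_4}\omega$ has probability $o(\omega)$, so it contributes $o(\omega^2)$
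to the expected area. Outside this event $\Xi-\Theta=o(1)$, so we may assume that
$\Theta,\Theta'=\theta_0+o(1)$. Let $d_1,d_2$ be the smallest singular values of
$V-\Theta$ and $V'-\Theta'$. On $\cR_e\cap\cR_{e'}$ we have
\[
d_1\lesssim\omega+\tau^2/d_2,\qquad d_2\lesssim\omega+\tau^2/d_1,
\qquad\text{hence}\qquad\min(d_1,d_2)\lesssim\omega+\tau .
\]
The last condition confines one of the two variables to a fixed set of length
$O(\omega+\tau)$. The other one is then confined by (2) to a set of length $O(\omega)$.
So the area is $O(\omega(\omega+\tau))$, and after division by $\omega^2$ this bound is
uniformly integrable. Finally, with probability $1-o_K(1)$ we have
$\tau\le K^{-1/4}\omega$ and $\im\Theta,\im\Theta'\ge c\omega$. Then
$\|\Xi-\Theta\|\lesssim K^{-1/2}\omega$, likewise for $e'$, and the area is at most
$\omega^2(|I|+o_K(1))^2$.

Altogether, $\EE Y^2\le(1+o_K(1))(\EE Y)^2$. By exchangeability, every bounded function
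$F$ of the spectrum satisfies
\begin{equation}\label{palm}
\EE[F\,|\,\cR_e]=\EE[FY]/\EE Y=\EE F+o_K(1).
\end{equation}

{\it The conditioned process.} Let $s^{(12)}$ be defined by \eqref{sdef}, with the
eigenvalues of $H^{(12)}$. Then
\[
s_N=s^{(12)}-\partial_w\log\det\big(V-\Xi(E+\Delta w)\big).
\]
Without conditioning, $V-\Xi=-\theta_0+o(1)$ in probability, so the law of $s^{(12)}$
also tends to $\nu$. The conditioning on $\cR_e$ changes the law of $H^0$ by only
$o_K(1)$ in total variation. Let $x_j,u_j$ now be the rescaled eigenvalues and the
eigenvectors of $H^{(12)}$, and put $\mathbf g_j=(N/v)^{1/2}A^*u_j\in\CC^2$. By
\eqref{Xi} and \eqref{omega},
\[
\frac{\Xi(E+\Delta w)-\re\Xi(z_K)}\omega
=\sum_j\mathbf g_j\mathbf g_j^*\Big(\frac1{x_j-w}-\re\frac1{x_j-iK}\Big)+o(1).
\]
This is tight for fixed $K$, and the tails of the sum are small by \eqref{tails}. On
$\cR_e$, the matrix $V-\re\Xi(z_K)$ has eigenvalues $\omega\chi$ and $-2\theta_0+o(1)$.
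The eigenvector of the first one is $y+o(1)$, where $\sigma y=y$. We apply Lemma
\ref{deloc} to $H^{(12)}$. Lindeberg's theorem then shows that any finitely many of the
$y^*\mathbf g_j$ with bounded $x_j$ converge to independent standard complex Gaussians,
independent of the $x_j$. Therefore, in law,
\[
\frac{\det(V-\Xi(E+\Delta w))}{-2\theta_0\omega}=\chi-\zeta(w)+\re\zeta(iK)+o_K(1).
\]
By \eqref{sinf}, $\re\zeta(iK)\to0$ in probability as $K\to\infty$. Together with
\eqref{palm}, this shows that $\nu$ is invariant under $|I|^{-1}\int_IT_\chi\,\rd\chi$.
Now shrink $I$ to a point. \qed

For an $N\times N$ Hermitian matrix $X$ put $s[X](w)=\Tr(X-w)^{-1}-a_N$. Thus
$s_N=s[X]$ for $X=(H-E)/\Delta$. Let $\mathcal G$ be an independent GUE matrix with
entries of variance one, and let $X_T=X+\sqrt T\,\mathcal G+a_NT$.

\begin{lemma}\label{gue}
For $X=(H-E)/\Delta$ and every fixed $T>0$, the law of $s[X_T]$ converges to $\nu$.
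\end{lemma}

\pf If $\gamma\in\CC^N$ is a standard Gaussian vector, then
$s[X-\gamma\gamma^*/(a_N+\chi)]$ has the law of $T_\chi s[X]$. Let $k$ be even, and let
$\chi_l=(-1)^l(k/T)^{1/2}$ for $1\le l\le k$. By Lemma \ref{inv} and continuity, the law
of $s[X-\sum_l\gamma_l\gamma_l^*/(a_N+\chi_l)]$ tends to $\nu$. We replace the summands,
one at a time, by $\chi_l^{-1}\mathcal G_l+a_N\chi_l^{-2}-\chi_l^{-1}$, with independent
GUE matrices $\mathcal G_l$. The result has the law of $X_T$.

Let $F$ be a smooth, compactly supported function of finitely many values $s(w_a)$. We
include $\bar w_a$ among the points, and $\partial_a$ denotes the derivative in
$s(w_a)$. Put
\[
\mathcal AF=\sum_as'(w_a)\partial_aF,\qquad
\mathcal BF=\sum_a(ss')(w_a)\partial_aF
+\frac12\sum_{a,b}\sum_j\frac{\partial_a\partial_bF}{(x_j-w_a)^2(x_j-w_b)^2}.
\]
We claim that adding either summand to any matrix changes the expectation of $F$ by
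\begin{equation}\label{step}
\chi^{-1}\mathcal AF+\chi^{-2}\big(\tfrac12\mathcal A^2+\mathcal B\big)F+O(|\chi|^{-3}),
\end{equation}
uniformly in that matrix and in $N$. Note that a bound on one value of a Nevanlinna
function bounds all its derivatives locally. For the Gaussian summand, \eqref{step} is
the Taylor expansion of the semigroup generated by
$\chi^{-1}\mathcal A+\chi^{-2}\mathcal B$. For the rank one summand, we have
$|T_\chi s-s|\le1/|\im w|$, so only bounded $s$ matter, and then $\zeta$ has bounded
moments. We expand $\zeta'/(\chi-\zeta)$ in $1/\chi$ and use
\[
\EE\zeta'=s',\qquad\EE\zeta\zeta'=ss'+\tfrac12s'',\qquad
\EE\zeta'(w_a)\zeta'(w_b)=s'(w_a)s'(w_b)+\sum_j\frac1{(x_j-w_a)^2(x_j-w_b)^2}.
\]
This gives \eqref{step} again. The total replacement error is $O(k^{-1/2})$, and we let
$k\to\infty$. \qed

The last ingredient is a deterministic statement, proved in Appendix \ref{sec:gauss}.

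\begin{lemma}\label{saddle}
Let $X$ be deterministic and $T=T_N\to\infty$. Suppose that $s[X](Tw)\to i$ locally
uniformly in $\im w>0$. Then the eigenvalues of $X_T$ converge to the sine process of
intensity $1/\pi$.
\end{lemma}

\section{Proof of the Main Theorem \ref{main}}\label{sec:proof}

In regimes (I) and (II) it suffices to prove convergence in law. Indeed, the number of
$x_j$ in a compact set is $O(\im s_N(i))$, and this has bounded moments. So \eqref{sine}
follows.

\medskip\noindent
{\it Regime (I).} We use the following case of \cite[Theorem 1.9]{BH}. Let $s=s_N$ have
the form \eqref{sdef} and finite moments. Suppose that for every $k\ge0$, uniformly for
$w,w_1,\dots,w_k$ in compact subsets of $\CC\setminus\RR$,
\begin{equation}\label{BH}
\EE\Big[(s(w)^2+1)\prod_ls(w_l)
+\sum_l\sum_j\frac1{(x_j-w)(x_j-w_l)^2}\prod_{l'\ne l}s(w_{l'})\Big]\to0 .
\end{equation}
Then $\sum_j\delta_{x_j}$ converges in law to the sine process of intensity $1/\pi$.

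In this regime $v=1$, $\e=o(\kappa)$, $\kappa\asymp J_0^2$ and $R=(2i+o(1))J_0$ for
$\im w>0$. Hence
\[
P=J_0^2\big(s^2+1+o(1)(1+|s|)\big),
\]
and $s$ has bounded moments by Proposition \ref{local}. We apply Lemma \ref{loop} with
$\eta=\Delta$, $F=\prod_ls(w_l)$ and $W=\prod_l(1+|s(w_l)|)$. The jump term is $O(\e)$ by
\eqref{pick}. Dividing by $J_0^2$ gives \eqref{BH}.

\medskip\noindent
{\it Regime (II).} If $T_N\to\infty$ slowly enough, then Lemma \ref{gue} still holds with
$T=T_N$. By \eqref{sinf} and Vitali's theorem, we may also assume that $s_N(T_Nw)\to i$
locally uniformly, in probability. Lemma \ref{saddle}, applied conditionally on $H$,
shows that under $\nu$ the poles form the sine process. This holds for every
subsequential limit $\nu$, which completes the proof of part (i).

\medskip\noindent
{\it Regime (III).} Put $\tilde s(w)=(m-m_*)(E+\Delta w)/J_0$. By Proposition \ref{local}
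and \eqref{Gam}, $|m-m_*|\prec J(\Delta)\le N^{-c}r_0$ for $w$ in compact subsets of
$\CC\setminus\RR$. Since $RJ_0=(1+o(1))\e_*$, we have $P=(1+o(1))\e_*\tilde s$ w.v.h.p.
In particular $\tilde s$ has bounded moments. Let $F=\prod_l\tilde s(w_l)$ and
$W=\prod_l(1+|\tilde s(w_l)|)$. The first term on the right side of \eqref{loopeq} is
$O(J(\Delta)J_0)=o(\e)$. Hence, with $z=E+\Delta w$,
\begin{equation}\label{mecke}
\EE[\tilde s(w)F]=\frac1\pi\,\EE\Big[{\bf 1}_\cT\int_\RR
\frac{F_\theta-F^0}{\theta-\vartheta(z)}\,\rd\theta\Big]+o(1).
\end{equation}

Next we relate $\tilde s$ to the points. Let $\psi(x)=\sum_lb_l/(x-w_l)$ be a rational
function with simple nonreal poles that is $O(|x|^{-n_0})$ at infinity. Then
$\sum_lb_lw_l^k=0$ for $k<n_0-1$. The function $m_0(z)$ is analytic in a disc of radius
$cr_0^2\ge N^c\Delta$ around $E$. Moreover,
\[
m_*(z)=m_0(z)+\text{const}\pm iJ_0+o(J_0),\qquad\pm\im w>0,
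\]
with a real constant. So, if $n_0$ is a large enough constant,
\begin{equation}\label{psi}
\sum_j\psi(x_j)=\frac1\pi\int\psi+\sum_lb_l\,\tilde s(w_l)+o(1).
\end{equation}
Taking $F=1$ in \eqref{mecke} and $\psi>0$ in \eqref{psi}, we find that
$\limsup_N\EE\#\{j:|x_j|\le K\}\le CK$ for $K\ge1$.

We claim that there are random $\vartheta_1\in\RR$ and $\Lambda>0$ such that
\begin{equation}\label{lin}
\vartheta(E+K\Delta w)=\vartheta_1+\Lambda\,(w+o(1))
\end{equation}
in probability, locally uniformly in $w$. Here either $g\to0$ and $K=1$, or $g=O(1)$ and
we let $K\to\infty$ after $N\to\infty$. With the notation of the proof of Lemma
\ref{inv} and $\hat x_j=x_j/K$, formula \eqref{Xi} gives
\[
\Xi(E+K\Delta w)-\re\Xi(z_K)=w\im\Xi(z_K)
+\frac\omega K\sum_j\frac{(1+w^2)\,\mathbf g_j\mathbf g_j^*}{(\hat x_j-w)(1+\hat x_j^2)} .
\]
Let $\Lambda=K\Delta+\frac\omega K\sum_j(1+\hat x_j^2)^{-1}$. By \eqref{rJ} and the
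tightness of $\tilde s$, we have $\Lambda\gtrsim K\Delta/r_0\asymp K\omega/g\gg\omega$
with probability tending to one. Lemma \ref{quad}(a) therefore gives
$\im\Xi(z_K)=\Lambda(1+o(1))$. In the last sum, the terms with $|\hat x_j|\le K'$
contribute $O(K'\omega)$ in probability, by the counting bound and interlacing. The
other terms contribute $O(\Lambda/K')$. So the left side equals $\Lambda(w+o(1))$. As
$\vartheta$ is a simple eigenvalue of $\sigma\Xi$, and the corresponding eigenvalue of
$\sigma\re\Xi(z_K)$ is real, \eqref{lin} follows.

Suppose that $g\to0$. We substitute $\theta=\vartheta_1+\Lambda x$ in \eqref{mecke}. The
integral is uniformly integrable by \eqref{pick}, so
\[
\EE\Big[\tilde s(w)\prod_l\tilde s(w_l)\Big]=\frac1\pi\int_\RR\EE\Big[\prod_l
\Big(\tilde s(w_l)+\frac1{x-w_l}\Big)-\prod_l\tilde s(w_l)\Big]\frac{\rd x}{x-w}+o(1).
\]
This recursion determines all joint moments. It is the one satisfied by the compensated
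integrals of $(x-w)^{-1}$ with respect to the Poisson process of intensity $1/\pi$. By
\eqref{psi}, the joint moments of the sums $\sum_j\psi(x_j)$ converge to those of this
process. Every function in $C_c(\RR)$ can be approximated by such $\psi$, up to an
arbitrarily small multiple of a fixed positive one. So the correlation functions
converge, and the convergence in law follows by the method of moments.

Finally, suppose only that $g=O(1)$. We use \eqref{mecke} with $F=\tilde s(Kw')$, and
then \eqref{lin}, to get
\[
K\,\EE[\tilde s(Kw)\tilde s(Kw')]=\frac1\pi\int_\RR\frac{\rd x}{(x-w)(x-w')}+o_K(1).
\]
Hence, for real $\psi$ as above,
\[
{\rm Var}\sum_j\psi(x_j/K)=K\Big(\frac1\pi\int\psi^2+o_K(1)\Big).
\]
For fixed $K$ these sums have bounded moments. Their tails are uniformly small, as one
sees from \eqref{psi} for a positive function that decays more slowly than $\psi$. So
the variances pass to any limiting point process. For the sine process they would stay
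bounded as $K\to\infty$. Thus no subsequence converges to the sine process, and part
(ii) is proved. \qed

\appendix
\section{Proof of Lemma \ref{saddle}}\label{sec:gauss}

Let $x_j$ be the eigenvalues of $X$, write $s=s[X]$, and put
\[
\phi(z)=\frac{(z+a_NT)^2}{2T}+\sum_j\log(z-x_j),\qquad\text{so that}\quad
\phi'(z)=\frac zT-s(z).
\]
By \cite{J}, the eigenvalues of $X_T$ are determinantal. Up to conjugation, the kernel is
\[
\mathcal K(t,t')=\frac1{(2\pi i)^2T}\oint\rd z\int\rd w\,
\frac{e^{\phi(w)-\phi(z)+(zt-wt')/T}}{w-z},
\]
where the $z$-contour encloses the $x_j$ and the $w$-contour is a vertical line disjoint
from it. Let $y(x)$ be the smallest $y\ge0$ with $\sum_j|x_j-x-iy|^{-2}\le1/T$. The
function $\re\phi(x+iy)$ is concave in $y^2$, and its maximum $\Phi(x)$ is attained at
$y(x)$. By Biane \cite{Bi}, $\Phi'(x)=\phi'(x+iy(x))$ is real and increasing. So $\Phi$
is convex.

By the hypothesis, for $|x|\le T$ we have
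\[
y(x)=(1+o(1))T,\qquad y'(x)=o(1),\qquad \Phi''(x)=(1+o(1))/T .
\]
Also, $\phi$ has a critical point $z_c=x_c+iy_c=T(i+o(1))$ on this curve. Convexity in
$x$ and concavity in $y^2$ give, for all real $x,y$,
\begin{equation}\label{descent}
\Phi(x)-\Phi(x_c)\ge c\min\Big\{\frac{(x-x_c)^2}T,\,|x-x_c|\Big\},\qquad
\re\phi(x_c+iy)-\Phi(x_c)\le-c\,\frac{(|y|-y_c)^2}T .
\end{equation}

We move the $w$-contour to $\re w=x_c$ and the $z$-contour to the curves
$x\pm i\max(y(x),1)$. On these curves $\re\phi\ge\Phi(x)-1/(2T)$. To bound their length,
note that $q(x)=x^2+y(x)^2$ is convex. Indeed, its epigraph is the set
\[
\Big\{(x,q):\ q\ge x^2,\ \ \sum_j(q-2xx_j+x_j^2)^{-1}\le1/T\Big\},
\]
which is convex. If $y^2\ge x^2+8T^2$, then $|x_j-x-iy|^2\ge\frac12|x_j-4iT|^2$. Since
$\sum_j|x_j-4iT|^{-2}=(1+o(1))/(4T)$, it follows that $q\le2x^2+8T^2$. By convexity
$|q'|\lesssim|x|+T$, so $|\rd z|\lesssim(|x|+T)\rd x$ on the contour.

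The crossing of the contours produces the term
\[
\frac1{2\pi iT}\int_{\bar z_c}^{z_c}e^{z(t-t')/T}\rd z\longrightarrow
\frac{\sin(t-t')}{\pi(t-t')} .
\]
In the remaining double integral, the part with $|x-x_c|\ge T/2$ is exponentially small
by \eqref{descent}. The rest is at most
\[
\frac CT\iint_{\RR^2}\frac{e^{-c(\xi^2+\upsilon^2)/T}}{|\xi+i\upsilon|}\,\rd\xi\,\rd\upsilon
=O(T^{-1/2}).
\]
These estimates are locally uniform in $t,t'$, and the lemma follows. \qed

\begin{thebibliography}{99}\small
\bibitem{A} A. Aggarwal, Bulk universality for generalized Wigner matrices with few
moments. arXiv:1612.00421.
\bibitem{ABL} A. Aggarwal, C. Bordenave, P. Lopatto, Mobility edge for L\'evy matrices.
arXiv:2210.09458.
\bibitem{ALY} A. Aggarwal, P. Lopatto, H.-T. Yau, GOE statistics for L\'evy matrices.
J. Eur. Math. Soc. 23 (2021).
\bibitem{ABP} A. Auffinger, G. Ben Arous, S. P\'ech\'e, Poisson convergence for the
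largest eigenvalues of heavy tailed random matrices. Ann. Inst. H. Poincar\'e Probab.
Stat. 45 (2009).
\bibitem{BM} F. Benaych-Georges, A. Maltsev, Fluctuations of linear statistics of
half-heavy-tailed random matrices. Stochastic Process. Appl. 126 (2016).
\bibitem{Bi} P. Biane, On the free convolution with a semi-circular distribution.
Indiana Univ. Math. J. 46 (1997).
\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix
statistics. arXiv:2607.07617.
\bibitem{EPRSY} L. Erd\H os, S. P\'ech\'e, J. Ram\'{\i}rez, B. Schlein, H.-T. Yau, Bulk
universality for Wigner matrices. arXiv:0905.4176.
\bibitem{ERSY} L. Erd\H os, J. Ram\'{\i}rez, B. Schlein, H.-T. Yau, Universality of
sine-kernel for Wigner matrices with a small Gaussian perturbation. Electron. J. Probab.
15 (2010).
\bibitem{Hi} Z. Himwich, Rising GUE eigenvalue process from a fixed level.
arXiv:2604.27619.
\bibitem{J} K. Johansson, Universality of the local spacing distribution in certain
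ensembles of Hermitian Wigner matrices. Comm. Math. Phys. 215 (2001).
\bibitem{J2} K. Johansson, Universality for certain Hermitian Wigner matrices under weak
moment conditions. arXiv:0910.4467.
\bibitem{LSY} B. Landon, P. Sosoe, H.-T. Yau, Fixed energy universality of Dyson
Brownian motion. Adv. Math. 346 (2019).
\bibitem{LS} J. O. Lee, K. Schnelli, Local law and Tracy--Widom limit for sparse random
matrices. Probab. Theory Related Fields 171 (2018).
\bibitem{LY} J. O. Lee, J. Yin, A necessary and sufficient condition for edge
universality of Wigner matrices. Duke Math. J. 163 (2014).
\bibitem{NV} J. Najnudel, B. Vir\'ag, The bead process for beta ensembles. Probab.
Theory Related Fields 179 (2021).
\bibitem{Sh} T. Shcherbina, On universality of bulk local regime of the deformed
Gaussian unitary ensemble. J. Math. Phys. Anal. Geom. 5 (2009).
\bibitem{SW} P. von Soosten, S. Warzel, The phase transition in the ultrametric ensemble
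and local stability of Dyson Brownian motion. Electron. J. Probab. 23 (2018).
\bibitem{So} A. Soshnikov, Poisson statistics for the largest eigenvalues of Wigner
random matrices with heavy tails. Electron. Comm. Probab. 9 (2004).
\bibitem{TV} T. Tao, V. Vu, Random matrices: universality of local eigenvalue
statistics. Acta Math. 206 (2011).
\bibitem{TV2} T. Tao, V. Vu, Random matrices: universality of local eigenvalue
statistics up to the edge. Comm. Math. Phys. 298 (2010).
\end{thebibliography}
\end{document}
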